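\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}
\newcommand{\F}{\mathcal F}
\newcommand{\eps}{\varepsilon}

\title{Finding Simple Closed Quasigeodesics\\ in Polynomial Time on Convex Polyhedra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a sphere with cone points, closed geodesics can be detected by shortening cycles with 2 segments. We give an algorithm for the analogous problem on convex polyhedra. It finds a simple closed quasigeodesic in a number of real-number operations that is polynomial in the number of vertices and independent of the shape. This answers a question raised by O'Rourke and Wyman in 1990.
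\end{abstract}

\section{Introduction}

A curve on a convex polyhedron is a \emph{quasigeodesic} if at each of its points the surface angle on either side is at most $\pi$. Pogorelov \cite{Pog} proved in 1949 that every convex polyhedron carries simple closed quasigeodesics. His proof approximates the polyhedron by smooth surfaces and does not locate the curves. In 1990 O'Rourke and Wyman asked for a polynomial-time algorithm that finds a closed quasigeodesic, preferably a simple one; see \cite[Open Problem 24.24]{DO} and the history in \cite{DHK}.

The first algorithm is due to Demaine, Hesterberg and Ku \cite{DHK}. On the real RAM it takes time $O(\omega_{\min}^{-2}A^2n\log n)$, where $n$ is the number of vertices, $\omega_{\min}$ is the smallest curvature of a vertex, and $A$ is the ratio of the longest edge to the smallest feature size of a face. Its output may cross itself. Chartier and de Mesmay \cite{CdM} gave an algorithm for a simple closed quasigeodesic whose running time is exponential in both $n$ and $A$. Neither $A$ nor $1/\omega_{\min}$ is bounded in terms of $n$. We remove both parameters, as well as the exponential.

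\begin{theorem}\label{thm:main}
Given a convex polyhedron in $\mathbb R^3$ with $n$ vertices, a simple closed quasigeodesic on it can be found in time $n^{O(1)}$ on the real RAM.
\end{theorem}

\begin{corollary}\label{cor:main}
For any $\delta\in(0,1)$, one can find in time $(n/\delta)^{O(1)}$ a simple closed quasigeodesic that is at most $1+\delta$ times as long as any closed quasigeodesic.
\end{corollary}

Our real RAM has arithmetic, comparisons, real roots of polynomials of bounded degree, $\cos$ and $\arccos$, and no floor function. This is slightly more than in \cite{DHK}, where square roots suffice. We make no claim about bit complexity, for which sums of square roots are a known obstacle \cite{DHK}, and the exponent we obtain is large. The curve we find passes through at most one vertex, so it is of the kind conjectured to exist by O'Rourke and V\^ilcu \cite{OV}.

Our approach has features in common with the method of cycles with 2 segments, due to Calabi and Cao \cite{CC} and Nabutovsky and Rotman \cite{NR}, in the form that J.~Chen \cite{Ch} gave it for orbifold spheres. There, single loops and figure eights belong to one space, a segment is recorded through a chain of charts, and a descent at the breakpoints is combined with Birkhoff's replacement of segments by shorter ones. We record segments through strips of triangles, which make sense for arbitrary cone angles. In place of sweepouts we use Poincar\'e's condition that a curve should halve the total curvature \cite{Po,Cr}. A descent determines the shape of a minimizing cycle, and a replacement process lets us compute a cycle that is at least as good.

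The difficulty is that there are exponentially many ways to halve the curvature. We therefore decide the sides of the vertices one at a time, in order of decreasing curvature. Before each decision we find a cycle shorter than every remaining cycle whose regions all have noticeably less than half of the curvature. A descent from it cannot undo the decision. The search for this cycle rounds curvatures, and the rounding error is paid for by a small multiple of the distance to a vertex, added to the length in the spirit of Ekeland's principle \cite{Ek}. The added term also makes the minimizers almost geodesic, and this is what allows us to control self-intersections.

Section \ref{sec:prelim} fixes notation and treats parallel curves. Section \ref{sec:cycles} introduces the spaces of cycles, Section \ref{sec:descent} the descent, and Section \ref{sec:replace} the replacement process, with one proof deferred to the Appendix. Section \ref{sec:compare} compares a minimizer with its replacement. The algorithm and the proofs of the two results are in Section \ref{sec:proof}.

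\section{Preliminaries}\label{sec:prelim}

\subsection{Polyhedra and Polygons}

Let $P$ be the boundary of a 3-dimensional convex polytope, with intrinsic distance $d$ and vertex set $V=\{v_1,\dots,v_n\}$. The curvature $\omega(v)\in(0,2\pi)$ is $2\pi$ minus the total angle at $v$. We number the vertices so that $\omega_k=\omega(v_k)$ is non-increasing. For $X\subset P$, let $\omega(X)$ be the total curvature of $X\cap V$, so that $\omega(P)=4\pi$. We fix $\delta\in(0,10^{-3}]$ and put
\[
K=10^3n^3,\qquad \eps=\frac{\delta}{10^3K^2},\qquad \tau_k=\eps\,\omega_k .
\]
Triangulate the faces, and cut each triangle into three at its incentre. In the resulting triangulation every angle at a point of $V$ is less than $\pi/2$. There are at most $9n$ edges. Each is a segment in $\mathbb R^3$, hence the unique shortest path between any two of its points. The word \emph{vertex} is reserved for points of $V$.

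A \emph{cycle} is a closed Lipschitz curve $c$ on $P$, and $L(c)$ is its length. Its \emph{regions} are the components of the complement of its image, which are open discs. When a region is compared with a subset of $V$, we mean its set of vertices. A \emph{polygon} is a cycle made of finitely many geodesic segments.

A region $G$ of a non-constant polygon $c$ has a boundary walk $\partial G$. We have $L(\partial G)\le L(c)$, since an arc with $G$ on both sides is a bridge, which $c$ traverses at least twice. Every passage of $\partial G$ through a vertex counts as a corner. The \emph{turning} $\kappa$ at a corner is $\pi$ minus the angle inside $G$, and the Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
\omega(G)+\sum\kappa=2\pi .
\end{equation}

A set is \emph{heavy} if its curvature exceeds $2\pi$. A \emph{separator} is a cycle with no heavy region, and $\ell$ is the infimum of the lengths of separators. A very short cycle has a region containing all vertices but at most one, so $\ell>0$. By \eqref{eq:GB}, every closed quasigeodesic is a separator.

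We use two algorithmic results. A list containing the edge sequences of all shortest paths on $P$ can be computed in polynomial time \cite{AAOS}. By unfolding, this describes $d$ through polynomially many polynomial inequalities of bounded degree. Next, when the degree and the number of variables are bounded, cylindrical algebraic decomposition eliminates quantifiers and finds connected components in polynomial time \cite{BPR}.

\subsection{Parallel Curves}

Let $c$ be a polygon, possibly constant, with a heavy region $G_0$. Let $G_t$ be the heavy component of $\{d(\cdot,c)>t\}$. It exists for $t$ in an interval $[0,t^*)$, and we put
\[
U(c)=L(c)+\int_0^{t^*}\bigl(\omega(G_t)-2\pi\bigr)\,dt .
\]

\begin{lem}\label{lem:parallel}
There are a separator $c^\sharp$ with $L(c^\sharp)\le U(c)$ and a heavy set $Y\subset G_0\cap V$ such that each region of $c^\sharp$ is contained in $Y$ or disjoint from $Y$. The number $U(c)$ and the vertex sets of the regions of $c^\sharp$ can be computed in time polynomial in the sizes of $P$ and $c$.
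\end{lem}

\begin{proof}
The length estimate is the classical one for parallel curves; see \cite{BZ}. Each $G_t$ is a disc, because $\{d(\cdot,c)\le t\}$ is connected. For all but finitely many $t$ its boundary consists of segments and concave circular arcs, meeting at convex corners with turnings $\alpha_i$. If $\phi$ is the total angle of the arcs, then
\[
\frac{d}{dt}L(\partial G_t)=\phi-\sum2\tan(\alpha_i/2)\le\phi-\sum\alpha_i=\omega(G_t)-2\pi .
\]
At the exceptional times, parts of the boundary can only disappear or split off. Hence $L(\partial G_t)\le U(c)$.

Let $c^\sharp$ be a uniform limit of curves $\partial G_t$ as $t\to t^*$. Put $Q=\bigcap_{t<t^*}G_t$ and $Y=Q\cap V$, so that $Y$ is heavy. The image of $c^\sharp$ is $Q\cap\{d(\cdot,c)=t^*\}$. A region that meets $Q$ lies in $Q$ and is a component of $\{d(\cdot,c)>t^*\}$, so it is not heavy. Every other region misses $Y$, so it is not heavy either. All these sets are semialgebraic in a bounded number of variables, which gives the last assertion.
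\end{proof}

If $c$ is already a separator, we put $c^\sharp=c$ and $U(c)=L(c)$. In either case $\ell\le U(c)$.

\section{Separating Cycles}\label{sec:cycles}

\subsection{The Spaces of Cycles and the Functional}

An \emph{ideal} is a non-empty family $\F$ of subsets of $V$ that is closed under taking subsets. An \emph{$\F$-cycle} is a cycle all of whose regions belong to $\F$. For a vertex $v$ and $\lambda\in[0,1)$, put
\[
E(c)=L(c)+\lambda\,d(v,c).
\]

\begin{lem}\label{lem:exist}
The functional $E$ attains its minimum on $\F$-cycles, and among the minimizers there is one nearest to $v$. Every minimizer is a polygon.
\end{lem}

\begin{proof}
A cycle through all the vertices is an $\F$-cycle. The vertices of a region are joined by a compact tree inside it, and this tree is disjoint from all nearby cycles. So uniform limits of $\F$-cycles are $\F$-cycles, and existence follows from the Arzel\`a--Ascoli theorem.

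Let $c$ be a minimizer. If two vertices lie in different regions, some closed subarc of $c$ has non-zero winding number in the sphere punctured at these two. Indeed, otherwise the angular coordinate would have a continuous branch on the image of $c$, contradicting Borsuk's separation criterion. Mark the two end times of such a subarc for each such pair. Mark also one passage through each vertex on $c$, and one passage through a point nearest to $v$. A small change of $c$ between marked times gives an $\F$-cycle that is no farther from $v$. Hence $c$ is geodesic between marked times.
\end{proof}

\subsection{Admissible Cycles}\label{subsec:adm}

Put $B_j=\{v_1,\dots,v_j\}$. Suppose that the sides of the first $m$ vertices have been decided, which means that a subset $S\subset B_m$ has been chosen.

\begin{defn}
A set $X\subset V$ is \emph{$j$-large} if $\omega(X)>2\pi-\tau_j$. For $j\le m$ it is \emph{$j$-correct} if $X\cap B_j$ equals $S\cap B_j$ or $B_j\setminus S$. It is \emph{$m$-admissible} if it is $j$-correct for every $j\le m$ for which it is $j$-large. A cycle is $m$-admissible if all its regions are.
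\end{defn}

\begin{lem}\label{lem:trace}
Let $H$ and $X$ have curvatures within $2\tau_j$ of $2\pi$, and let $H$ be $j$-correct. If $H$ and $X$ are nested or disjoint, then $X$ is $j$-correct.
\end{lem}

\begin{proof}
The difference of the two sets, or the complement of their union, has curvature at most $4\tau_j<\omega_j$. So it contains no vertex of $B_j$.
\end{proof}

We use three kinds of \emph{settings} $(m,v,\lambda)$:
\begin{itemize}
\item[(i)] the initial setting $(0,v_1,0)$;
\item[(ii)] for $1\le k\le n$, the settings of stage $k$, in which $m=k-1$, $\lambda=\tau_k/(100n)$, and $v$ is any vertex with $\omega(v)\ge\tau_k/(2n)$;
\item[(iii)] the final setting $(n,v_1,0)$.
\end{itemize}
In all of them $\lambda<\omega(v)/\pi$ and $\lambda\le\eps$. Put $\sigma=\lambda/100$, and let $\mu$ be the weight on $V$ obtained from $\omega$ by subtracting $\sigma$ at $v$. A set $X$ is \emph{light} if
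\[
\mu(X)\le\tfrac12\mu(V)=2\pi-\sigma/2 .
\]
The \emph{ideal of the setting} consists of the light $m$-admissible sets. It is an ideal by Lemma \ref{lem:trace}.

\begin{defn}
A \emph{target} of a setting with ideal $\F$ is a minimizer $c$ of $E$ on $\F$-cycles such that $c$ passes through a vertex, $E(c)\le1.01\,\ell$, and either $m=0$ or $c$ has an $m$-large region.
\end{defn}

A heavy region of a target contains $v$ and has curvature at most $2\pi+\sigma/2$. So $\ell\le U(c)\le L(c)+E(c)/100$, and a target is not constant. Applying Lemma \ref{lem:trace} to its $m$-large region gives the following property.
\begin{itemize}
\item[$(*)$] Every light set that is a union of regions of the target and of vertices on it belongs to $\F$.
\end{itemize}

\section{The Descent Process}\label{sec:descent}

\subsection{Descent at a Vertex}

\begin{lem}\label{lem:vertex}
Let $\lambda<\omega(v)/\pi$, and let $c$ be a non-constant polygon through a vertex $u$. There is a cycle with smaller $E$ whose regions have the same vertex sets as those of $c$, except that $u$ is added to one region adjacent to it.
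\end{lem}

\begin{proof}
In a small disc around $u$ the polygon is a star with at least two legs, counted with multiplicity. Move the centre a distance $t$ in some direction, and rejoin it to the ends of the legs by shortest paths. This has the stated effect on the regions.

At $t=0$ the length of a leg changes at the rate $-\cos\alpha$, where $\alpha$ is its angle with the chosen direction. Let $\theta=2\pi-\omega(u)$. The average of this rate over all directions is
\[
-\frac{\sin(\theta/2)}{\theta/2}\le-\frac{\omega(u)}{2\pi},
\]
since $\sin x\ge x(1-x/\pi)$ on $[0,\pi]$. If $u\ne v$ is a point of $c$ nearest to $v$, a shortest path to $v$ is one more leg, with weight $\lambda$. If $u$ is not a nearest point, then $d(v,c)$ does not grow. If $u=v$, it grows at rate at most $1$, and $\lambda<\omega(v)/\pi$. In each case the average rate of change of $E$ is negative.
\end{proof}

\subsection{Descent away from the Vertices}

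\begin{lem}\label{lem:slide}
For any ideal $\F$, a non-constant minimizer of $E$ that is nearest to $v$ passes through a vertex.
\end{lem}

\begin{proof}
Suppose that $c$ avoids $V$, and let $x\in c$ be nearest to $v$. View $c$ as a connected Eulerian multigraph. At a node with $2r$ edge ends in cyclic order, pair the $i$-th with the $(i+r)$-th. In a small disc around the node, replace the pairs by arbitrary arcs with the same endpoints. Any two of these arcs meet, and any two sectors are separated by one of them. So the graph stays connected and Eulerian, and no regions merge. The result is traced by an $\F$-cycle.

By minimality each pair is therefore straight, except possibly at $x$ when only one pair passes through $x$. Thus $c$ is a union of closed geodesics and of at most one geodesic loop based at $x$. None of them is repeated, again by minimality, so all crossings are transverse. Move the one through $x$ parallel to itself, towards $v$. Small such motions give $\F$-cycles.

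If it is a closed geodesic, its length does not change. If it has a corner at $x$, then the first variation of $E$ under motions of $x$ vanishes. So a shortest path from $x$ to $v$ continues the bisector of the corner, and moving $x$ a distance $s$ along this path adds exactly $\lambda s$ to the length. In both cases $E$ does not increase and $d(v,c)$ decreases, a contradiction.
\end{proof}

\subsection{The Shape of a Target}

\begin{thm}\label{thm:shape}
Let $c$ be a target through the vertex $u$. It has a region $G$ such that $b=\partial G$ has the same image and length as $c$. Fix a passage of $b$ through $u$, called the \emph{pin}, and a passage through a point $x$ nearest to $v$. Then the following hold.
\begin{itemize}
\item[(i)] The sets $G\cap V$ and $R=V\setminus(G\cup\{u\})$ are light, and $m$-correct up to the vertex $u$: each meets $B_m\setminus\{u\}$ in $S\setminus\{u\}$ or in its complement.
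\item[(ii)] If $b$ meets $V$ only at the pin, it has no corners other than the pin and $x$. Otherwise $\omega(G)\ge2\pi-2\lambda$ and $\sum|\kappa|\le5\lambda$.
\item[(iii)] The corners other than the pin satisfy $\sum|\kappa|\le5\lambda$, and both angles at the pin are at most $\pi+5\lambda$.
\item[(iv)] Pushed slightly into $G$ away from the pin, $b$ crosses fewer than $K$ edges.
\end{itemize}
\end{thm}

\begin{proof}
By Lemma \ref{lem:vertex} and $(*)$, each vertex $y$ on $c$ is adjacent to a region $G_y$ such that $G_y\cup\{y\}$ is not light. Two disjoint sets cannot both fail to be light, so all the $G_y$ are the same region $G$. For each such $y$ the set $V\setminus(G\cup\{y\})$ is light. By $(*)$ we obtain:
\begin{itemize}
\item[$(**)$] A cycle is an $\F$-cycle if it passes through a vertex of $c$ and none of its regions contains both a vertex of $G$ and a vertex outside $G$.
\end{itemize}
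In particular $b$ is an $\F$-cycle. Since $d(v,b)\le d(v,c)+L(c)-L(b)$ and $\lambda<1$, minimality gives $L(b)=L(c)$, and the images agree.

If $m\ge 1$, let $H$ be an $m$-large region of $c$. Either $H=G$ or $H\subset R$. In the second case $\omega(R\setminus H)<\tau_m+\sigma<\omega_m$, so $R\cap B_m=H\cap B_m$. As $H$ is $m$-correct, (i) follows.

The mod 2 winding number of $b$ takes one value on $G$ and the other value on all other regions. So $(**)$ applies to small deformations of $b$ away from $V$. If $b$ meets $V$ more than once, it also applies when we cut off, inside $G$, any one corner at a vertex with $\kappa>0$. Moving a corner along its bisector shortens $b$ at the rate $2\sin(|\kappa|/2)$. This costs nothing in $E$, except at $x$, where it costs at most $\lambda$. Therefore the only corner outside $V$ is $x$, and there $|\kappa|\le2\lambda$.

Suppose that $b$ meets $V$ more than once. Then $\kappa\le0$ at all corners other than $x$, and $\kappa\le2\lambda$ at $x$. By \eqref{eq:GB}, $\sum\kappa=2\pi-\omega(G)\ge-\sigma/2$. This proves (ii), and (iii) in this case. If instead $b$ meets $V$ only once, we use
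\[
-\sigma/2\le2\pi-\omega(G)\le\omega(u)+\sigma/2 .
\]
The turning $\kappa$ at the pin differs from the middle term by at most $2\lambda$. The two angles there are $\pi-\kappa$ and $\pi-\omega(u)+\kappa$, which gives (iii).

For (iv) we use an exchange argument of the kind found in \cite{CCELW}. By (ii), $b$ passes through each vertex at most twice, so its corners cut it into at most $3n$ geodesic pieces. These are simple, because a boundary walk never goes straight through a crossing. Fix a piece and an edge $e$, and consider the arcs of the piece that have both ends on $e$ and otherwise avoid $e$. Such an arc, closed up along $e$, splits $V$ into two parts. The arcs are disjoint in the disc $P\setminus e$, so they split the vertices in that disc in at most $2n$ ways. Allowing for the ends of $e$, at most $8n$ splittings of $V$ occur.

If two arcs gave the same splitting, we could replace both by the corresponding segments of $e$. This would shorten $b$, keep its corners, and preserve the mod 2 winding numbers of the vertices off $b$, up to a common constant. That contradicts minimality, by $(**)$. So each piece meets each of the at most $9n$ edges in at most $8n+1$ components. Pushing $b$ off a corner adds at most $9n$ crossings, and (iv) follows.
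\end{proof}

\section{The Replacement Process}\label{sec:replace}

We cut a target at the pin and at $x$, and replace its two segments by segments from a list of polynomial size. Throughout this section a setting and a vertex $u$ are fixed.

\subsection{Strips and Labels}

A \emph{strip} is a sequence of triangles $T_1,\dots,T_p$ together with a direction $\xi$ at $u$ pointing into $T_1$. Here $u$ is a corner of $T_1$, consecutive triangles share an edge $e_i=T_i\cap T_{i+1}$, the edge $e_1$ is opposite $u$, and $e_{i+1}\ne e_i$. We unfold the strip and carry $\xi$ along it by parallel transport. A \emph{path} in the strip is a broken line $x_0x_1\dots x_p$ with $x_0=u$, $x_i\in e_i$ for $0<i<p$, and $x_p\in T_p$.

\begin{defn}
A path is \emph{$\beta$-straight} if
\begin{itemize}
\item[(a)] each non-zero vector $x_i-x_{i-1}$ is within angle $\beta$ of $\xi$;
\item[(b)] for each $i<p$, some direction within $\beta$ of $\xi$ points out of $T_i$ through $e_i$ and, if $i>1$, into $T_i$ through $e_{i-1}$. Directions parallel to these edges are allowed.
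\end{itemize}
\end{defn}

Put $B^+=B_m\cup\{v\}$, $Z=V\setminus B^+$ and $\rho=\sigma/(10nK)$. Consider four integer functions $q$ on $V$. The first three are the indicators of
\[
S\setminus\{v\},\qquad (B_m\setminus S)\setminus\{v\},\qquad \{v\}.
\]
The fourth is $\lfloor\omega/\rho\rfloor$ on $Z$ and zero elsewhere; it is identically zero when $\lambda=0$. On $Z$ we have $\omega\le\omega_{m+1}$, so its values are $(n/\delta)^{O(1)}$ and can be found by comparisons.

Choose a vertex $r\ne u$ and, for each vertex $y\ne u$, a simple edge path from $r$ to $y$ that avoids $u$. For a strip, let $w(y)$ be its signed number of crossings with this path. The \emph{label} of the strip consists of the four sums $\sum_{y\ne u}q(y)w(y)$. For a loop at $u$ that avoids the other vertices, the $w(y)$ are its winding numbers, normalized by $w(r)=0$. Recording enclosed weight in this way is an idea of Park and Phillips \cite{PP}.

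\begin{lem}\label{lem:lists}
Given $T_1$ and $\xi$, one can compute in time $(n/\delta)^{O(1)}$ a list of strips with the following property. Take any $6\eps$-straight path in a strip with this initial data and $p\le K$ triangles. Then some listed strip with $p$ triangles has the same last triangle and the same label, has direction there within $p\eps$ of that of the given strip, and carries a $(p+6)\eps$-straight path to the same endpoint that is no longer.

In each listed strip, the endpoints of $(p+6)\eps$-straight paths form a computable convex polygon. On this polygon their least length is, piecewise, a constant plus the distance to a point, with $O(p)$ computable pieces.
\end{lem}

The proof is in the Appendix.

\subsection{Candidates}

Compute these lists for all triangles $T_1$ at $u$ and all $\xi$ in an $\eps$-dense set of directions. Take two listed strips with the same last triangle. Over all pairs of paths in them, straight as in Lemma \ref{lem:lists} and with a common endpoint $x$, minimize the total length plus $\lambda\,d(v,x)$. This is a semialgebraic problem in a bounded number of variables. The resulting cycle with 2 segments is called a \emph{candidate}. There are $(n/\delta)^{O(1)}$ candidates, and we can compute them all.

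The \emph{defect} of a polygon is the sum, over its corners, of the amount by which the larger of the two angles exceeds $\pi$, counted as zero if neither does. We call a polygon \emph{generic} if it has only transverse double points away from its corners, and meets $V$ at most once. By \eqref{eq:GB}, the curvature of a region of a generic polygon is at most $2\pi$ plus the defect.

\begin{lem}\label{lem:replace}
Let $b=\partial G$ be as in Theorem \ref{thm:shape}, with pin at $u$. There is a candidate $c$ through $u$ with $E(c)\le E(b)$ that is a limit, in position and length, of generic polygons $\hat c$ through $u$ with defect at most $\delta$. These have the same label as $b$ pushed into $G$, and their winding numbers satisfy $|w|\le2K$.
\end{lem}

\begin{proof}
Push $b$ into $G$, and cut it at the pin and at the middle of its passage by $x$. This gives two strips from $u$ with a common last triangle, each with at most $K$ triangles. They carry the two segments of $b$, one of which may be constant. By Theorem \ref{thm:shape}(iii), both segments are $6\eps$-straight for suitable choices of $\xi$. For condition (b), use the direction of $b$ itself; in a triangle that $b$ passes only at a corner, use its incoming or its outgoing direction there. Lemma \ref{lem:lists} provides two listed strips whose candidate $c$ has $E(c)\le E(b)$ and the same label.

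Follow the first strip and then the second one backwards. In the unfolding, all directions of $c$, and all directions furnished by (b), are within $\beta=5K\eps$ of a single direction $\xi$. We have to check that the strip does not make extra turns around a vertex $z$ while the path rests at $z$.

Measure the polar angle $\varphi$ at $z$ from $-\xi$. By (b), an edge at $z$ can be crossed with $\varphi$ increasing only if its polar angle is within $\beta$ of $[0,\pi]$ modulo $2\pi$. It can be crossed with $\varphi$ decreasing only if its polar angle is within $\beta$ of $[-\pi,0]$ modulo $2\pi$. Consecutive edges at $z$ are less than $\pi/2$ apart. Hence, modulo $2\pi$, the strip cannot go up across $(\pi,2\pi)$ or down across $(0,\pi)$. A path arriving along $\varphi\approx0$ therefore leaves along $\varphi\approx\pm\pi$, with error at most $\beta$. For the same reason, the initial and final directions of $c$ at $u$ are within $O(\beta)$ of those of $b$.

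We can thus push $c$ into the strip, away from all vertices except at the pin, and make it generic, with an arbitrarily small change of directions. There are at most $2K$ joints, each turning by at most $2\beta$. The angles at the pin are at most $\pi+4\beta$. So the defect is at most $30K^2\eps<\delta$.
\end{proof}

\section{Comparison Results}\label{sec:compare}

Let $b=\partial G$ come from a target, and let $c$ and $\hat c$ be as in Lemma \ref{lem:replace}, with $\hat c$ close to $c$. The vertex set of each region of $c$ lies in a region of $\hat c$. The candidate need not be simple, so equality of labels is not enough to control its regions. The missing information comes from its length.

\subsection{Winding Numbers of a Candidate}

\begin{lem}\label{lem:winding}
Let $D$ be a region of $\hat c$ with $\omega(D)\ge2\pi-\delta$. Then $\partial D$ covers $\hat c$. In particular, the winding number of any region differs from that of $D$ by at most $1$.
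\end{lem}

\begin{proof}
By \eqref{eq:GB}, the turnings of $\partial D$ sum to at most $\delta$. The negative ones come from the defect, so the positive ones sum to at most $2\delta$. At a double point, $D$ occupies no quadrant, one quadrant, or two opposite quadrants. So the edges of $\hat c$ that are not on $\partial D$ form closed polygons. These go straight through the double points of the first kind. At those of the second kind they turn by the same angle as $\partial D$. Hence they have defect at most $3\delta$.

Suppose there is such a polygon $c_1$, and put $c_2=\partial D$. All regions of $c_1$ and $c_2$ have curvature at most $2\pi+3\delta$. We estimate $U(c_i)$. Both $b$ and $c$ pass through $u$, so all of $b$ is within distance $1.1\ell$ of $c_i$. After time $1.1\ell$, the heavy component in the definition of $U(c_i)$ lies in a region of $b$. It then contains $v$ and has curvature at most $2\pi+\sigma/2$, and it disappears within a further time $d(v,b)$. Consequently
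\[
\ell\le U(c_i)\le L(c_i)+3.3\,\delta\ell+\sigma\,d(v,b)\le L(c_i)+0.1\,\ell .
\]
This gives $L(\hat c)\ge1.8\ell$, whereas $L(c)\le E(b)\le1.01\ell$. The contradiction proves the lemma.
\end{proof}

\subsection{Admissibility of a Candidate}

\begin{thm}\label{thm:compare}
In a setting of stage $k$, or in the final setting, the following hold.
\begin{itemize}
\item[(i)] For each region $D$ of $c$ with $\omega(D)\ge2\pi-\delta$, one of the sets $X=G\cap V$ or $X=R$ satisfies
\begin{equation}\label{eq:compare}
D\cap B^+\subset X,\qquad \omega(D)\le\omega(X)-\omega\bigl((X\cap B^+)\setminus D\bigr)+\sigma/3 .
\end{equation}
\item[(ii)] The separator $c^\sharp$ is $m$-admissible, and $U(c)\le E(b)$.
\end{itemize}
\end{thm}

\begin{proof}
Let $w^*$ and $w$ be the winding numbers, on $V\setminus\{u\}$, of the pushed-off $b$ and of $\hat c$. Add the same constant to both, so that $w^*$ takes the values $0$ and $1$. Its level sets are $G\cap V$ and $R$. By Theorem \ref{thm:shape}(i), $w^*$ is constant on the support of each of the first three label functions. Equality of the fourth label gives
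\[
\Bigl|\sum_{y\in Z\setminus\{u\}}\omega(y)\bigl(w(y)-w^*(y)\bigr)\Bigr|\le n\rho\,(2K+1)\le\sigma/3 .
\]
In the final setting $Z$ is empty.

The function $w$ is constant on $D$. Replacing $w,w^*$ by $1-w,1-w^*$ if necessary, we may assume that $w\le0$ on $D$. Then $w\le1$ everywhere, by Lemma \ref{lem:winding}. Put $X=\{w^*=0\}$. On the support of an indicator where $w^*=1$, equality of labels forces $w=1$. Hence $D\cap B^+\subset X$. Moreover $1-w$ is non-negative, and at least $1$ on $D$. So
\[
\omega(D\cap Z)\le\sum_{Z\setminus\{u\}}\omega\,(1-w)\le\omega(X\cap Z)+\sigma/3 .
\]
This proves (i).

Let $D$ be $j$-large for some $j\le m$. Then (i) applies, because $\tau_j<\delta$. Since $X$ is light, \eqref{eq:compare} shows that $\omega(X)$ is within $2\tau_j$ of $2\pi$ and that $D\cap B_j=X\cap B_j$. The $m$-large region of the target is contained in $X$ or disjoint from it. So $X$ is $j$-correct by Lemma \ref{lem:trace}, and therefore so is $D$. Thus $c$ is $m$-admissible. If $c$ is a separator, (ii) follows.

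Otherwise let $D$ be its heavy region. By \eqref{eq:compare}, $\omega(D)\le2\pi+\sigma$. If $v\notin D$, then \eqref{eq:compare} even gives $\omega(D)\le\mu(X)+\sigma/3\le2\pi$, which is impossible. So $v\in D$. As $\omega(v)>\sigma$, the heavy component has disappeared by time $d(v,c)$, and
\[
U(c)\le L(c)+\sigma\,d(v,c)\le E(c)\le E(b).
\]
The set $Y\subset D$ of Lemma \ref{lem:parallel} is $m$-correct by Lemma \ref{lem:trace}. A second application of that lemma shows that $c^\sharp$ is $m$-admissible.
\end{proof}

\section{Proof of the Theorem}\label{sec:proof}

We prove the following statement. It gives Theorem \ref{thm:main} for $\delta=10^{-3}$. It also gives Corollary \ref{cor:main}, because every closed quasigeodesic has length at least $\ell$.

\begin{theorem*}
A simple closed quasigeodesic of length at most $(1+\delta)\ell$, passing through at most one vertex, can be found in time $(n/\delta)^{O(1)}$.
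\end{theorem*}

Call a polygon \emph{terminal} in either of two cases. The first is that it is a simple closed quasigeodesic through exactly one vertex. The second is that it has a region whose turnings are all zero. A nearby parallel curve inside that region is then a simple closed geodesic, and is no longer than the polygon.

The algorithm stores a set $S$, a number $U_k$, and the vertex sets of the regions of a separator $c_k$ with $L(c_k)\le U_k$. Candidates are always computed for all choices of $u$, and constant ones are discarded.

\begin{itemize}
\item[(i)] \emph{Initial stage.} Compute the candidates $c$ of the initial setting. For one with the least $U(c)$, put $c_0=c^\sharp$ and $U_0=U(c)$. Put $S=\emptyset$.

\item[(ii)] \emph{Stage $k$, for $k=1,\dots,n$.} Compute the candidates of all settings of stage $k$. If one of them is terminal and has length at most $U_{k-1}$, output the corresponding curve and stop.

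Otherwise consider the pairs $(c^\sharp,U(c))$ for which $c^\sharp$ is $(k-1)$-admissible, together with $(c_{k-1},U_{k-1})$. Let $(c_k,U_k)$ be one with the least second entry. Take a $k$-large region of $c_k$, and decide whether to add $v_k$ to $S$ so that this region becomes $k$-correct.

\item[(iii)] \emph{Final stage.} Among the candidates of the final setting, find a terminal one of length at most $U_n$, and output the corresponding curve.
\end{itemize}

The running time is $(n/\delta)^{O(1)}$, by Lemmas \ref{lem:parallel} and \ref{lem:lists}. It remains to show that each step can be carried out. Let $W_k$ be the least length of a $(k-1)$-admissible separator that has no $k$-large region. It is attained, by Lemma \ref{lem:exist}.

\begin{lem}\label{lem:induction}
We have $U_0\le(1+\delta)\ell$. If the algorithm does not stop at or before stage $k\ge1$, then $U_k<W_k$, and stage $k$ ends with $c_k$ being $k$-admissible.
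\end{lem}

\begin{proof}
By Lemmas \ref{lem:exist} and \ref{lem:slide}, the initial setting has a target, of length $\ell$. Let $c$ be the candidate given by Lemma \ref{lem:replace}. Its regions have curvature at most $2\pi+\delta$, and the target lies within distance $\ell/2$ of it. So $U(c)\le\ell+\delta\ell/2$.

Now assume the lemma for the stages before $k$. If $k\ge2$, the inequality $U_{k-1}<W_{k-1}$ has the following consequence.
\begin{equation}\label{eq:large}
\text{Every $(k-1)$-admissible cycle of length $\le U_{k-1}$ has a $(k-1)$-large region.}
\end{equation}
If $W_k>U_{k-1}$, then certainly $U_k<W_k$. So suppose that $W_k\le U_{k-1}$, and let $a$ be a separator realizing $W_k$.

We first move $a$ onto a vertex whose curvature is not too small. Let $V'$ consist of the vertices with $\omega\ge\tau_k/(2n)$, so that $\omega(V\setminus V')\le\tau_k/2$. Consider the ideal of all sets $X$ such that $X\cap V'$ lies in one region of $a$. For this ideal and $\lambda=0$, choose a minimizer $a'$ as in Lemma \ref{lem:slide}. Then $L(a')\le W_k$, and every region of $a'$ has curvature at most $2\pi-\tau_k/2$. By Lemma \ref{lem:slide}, $a'$ passes through a vertex $v$. By Lemma \ref{lem:vertex}, $v\in V'$.

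We check that $a'$ is $(k-1)$-admissible. Let $X$ be a $j$-large region of $a'$ with $j<k$, and let $X'$ be the region of $a$ containing $X\cap V'$. Then $\omega(X')>2\pi-\tau_j-\tau_k/2$, and $X'\cap B_j=X\cap B_j$. By \eqref{eq:large} and Lemma \ref{lem:trace}, $X'$ is $j$-correct. Hence so is $X$.

Consider the setting of stage $k$ with this vertex $v$, and let $\F$ be its ideal. Then $a'$ is an $\F$-cycle with $E(a')\le W_k$. Let $E_{\min}$ be the minimum of $E$ on $\F$-cycles. By \eqref{eq:large}, every minimizer through a vertex is a target. Such a minimizer exists by Lemma \ref{lem:slide}; note that a constant minimizer would give $\ell\le U\le E_{\min}/100$, which is absurd. Theorem \ref{thm:compare}(ii) now gives $U_k\le E_{\min}\le W_k$.

Suppose that $E_{\min}=W_k$. We show that the algorithm then stops. In this case $a'$ is itself a target. Apply Theorem \ref{thm:shape} to it with $u=v$ and with $x$ at the pin. Its regions have curvature at most $2\pi-\tau_k/2<2\pi-2\lambda$, so the first alternative of (ii) holds. Hence $a'$ is a geodesic loop at $v$ bounding a region, and so it is simple. Thus $G\cap V$ and $R$ both have curvature at most $2\pi-\tau_k/2$.

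Let $c$ be the corresponding candidate. By Theorem \ref{thm:compare}, it is $(k-1)$-admissible, and its regions have curvature at most $2\pi-\tau_k/2+\sigma/3<2\pi-2\lambda$. So $c$ is an $\F$-cycle through $v$ with $E(c)\le E_{\min}$, and it is also a target. By the same argument, $c$ is a simple geodesic loop at $v$. Neither side is heavy, so both angles at $v$ are at most $\pi$, by \eqref{eq:GB}. Thus $c$ is terminal, and $L(c)\le W_k\le U_{k-1}$.

Therefore, if the algorithm continues, $U_k<W_k$. Then $c_k$ has a $k$-large region. This region is $(k-1)$-correct, so it can be made $k$-correct by the choice of $S$. Lemma \ref{lem:trace} shows that $c_k$ is then $k$-admissible.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Any curve output at a stage $k\le n$ has the required properties. Suppose that the final stage is reached. The cycles of the final setting are the $n$-admissible separators, and $c_n$ is one of them. So the minimizers have length at most $U_n<W_n$, and each has an $n$-large region. By Lemma \ref{lem:slide}, there is a target.

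Let $c$ be the corresponding candidate. Here $\sigma=0$, so Theorem \ref{thm:compare} shows that $c$ is an $n$-admissible separator. It is no longer than the target and passes through a vertex, so it is a target too. Apply Theorem \ref{thm:shape} to $c$ with $\lambda=0$. If $\partial G$ meets $V$ only once, then $c$ is a simple geodesic loop with both angles at most $\pi$. Otherwise all turnings of $G$ vanish. In both cases $c$ is terminal, and $L(c)\le U_n\le(1+\delta)\ell$.
\end{proof}

\appendix

\section{Pruning the Strips}

We prove Lemma \ref{lem:lists} by adapting the ``one angle, one split'' rule of Chen and Han \cite{CH}. Put $\beta_p=(p+6)\eps$, which is very small for $p\le K$.

The abstract union of the triangles of a strip is a flat disc with no interior vertices. In it, locally shortest paths are shortest and unique. Condition (a) is linear in the points $x_i$. So the endpoints of $\beta$-straight paths form a convex polygon, which is computed by propagating an interval from edge to edge. Cutting a corner preserves (a). Hence, if a point is reached by a $\beta$-straight path, the shortest path to it in the strip is $\beta$-straight. The lengths of these shortest paths are given by the standard funnel construction. This proves the second part of the lemma.

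We construct lists $\mathcal L_p$ of strips with $p$ triangles, starting from $\mathcal L_1=\{T_1\}$. The strip $T_1$ has one extension. For $p>1$, a strip has two extensions, through the two sides $g,g'$ of $T_p$ that meet at the corner $z$ opposite $e_{p-1}$. Call an extension \emph{live} if it carries a $\beta_p$-straight path. We discard the extensions that are not live.

\begin{lem}
If both extensions are live, then $z$ is the endpoint of a $\beta_p$-straight path.
\end{lem}

\begin{proof}
The directions within $\beta_p$ of $\xi$ that point in through $e_{p-1}$ form an arc. Each of them points out through $g$ or through $g'$, and both cases occur, by (b). These are closed conditions, so some direction $\zeta$ in the arc points out through both. The convex set of endpoints contains a point of $g$ and a point of $g'$. The ray from $z$ in the direction $-\zeta$ meets the segment between them. Extending the path to that meeting point in the direction $\zeta$ reaches $z$.
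\end{proof}

Divide the directions in each triangle into arcs of length at most $\eps$. The \emph{key} of a strip consists of $T_p$, $e_{p-1}$, the arc containing $\xi$, and the label. There are $(n/\delta)^{O(1)}$ keys. For each key, consider the strips in $\mathcal L_p$ with that key and with two live extensions. Let $I$ be one with the shortest path to $z$, and call this path $\gamma$. We keep both extensions of $I$. For each other such strip $J$, we discard one extension, as follows.

Let $Q$ be the disc formed by the longest common final part of $I$ and $J$. The two strips enter $Q$ through different edges $f_I$ and $f_J$. Name $g$ so that $f_I,f_J,z,g$ are in cyclic order on $\partial Q$, and discard the extension of $J$ through $g$.

To justify this, let $\gamma'$ be a $\beta_p$-straight path in $J$ ending on $g$. By the cyclic order, it meets $\gamma$ at some point $y$ of $Q$. Up to $y$, the path $\gamma$ is no longer than $\gamma'$. Otherwise, following $\gamma'$ to $y$ and then $\gamma$ would give a path to $z$ in $J$ shorter than $\gamma$. Now follow $\gamma$ to $y$ and then $\gamma'$. This gives a path in $I$ with the same endpoint as $\gamma'$ that is no longer than $\gamma'$. It is $\beta_{p+1}$-straight, since the directions of $I$ and $J$ in $Q$ differ by at most $\eps$.

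Let $\mathcal L_{p+1}$ consist of the remaining extensions. At most one strip per key keeps two of them, so $|\mathcal L_{p+1}|-|\mathcal L_p|$ is at most the number of keys. Hence the lists have polynomial size.

Finally, we verify the first part of Lemma \ref{lem:lists} by induction on $p$, adding the requirement that the last triangle is entered through the same edge. Take a $6\eps$-straight path through $p+1$ triangles. Apply the induction hypothesis to its part up to $e_p$, and let $J\in\mathcal L_p$ be the resulting strip. The direction of $J$ is within $p\eps$ of the original one. So the extension of $J$ through $e_p$ is live, condition (b) in $T_p$ being witnessed by the same direction as for the original path. If this extension was discarded, pass to $I$ as above, which changes the direction by at most $\eps$ and keeps the label. Appending the last segment of the original path gives the required $\beta_{p+1}$-straight path. \qed

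\begin{thebibliography}{99}

\bibitem{AAOS} P.~K. Agarwal, B.~Aronov, J.~O'Rourke and C.~A. Schevon, Star unfolding of a polytope with applications. \emph{SIAM J. Comput.} 26 (1997), 1689--1713.

\bibitem{BPR} S.~Basu, R.~Pollack and M.-F. Roy, \emph{Algorithms in Real Algebraic Geometry}. 2nd edition, Springer, 2006.

\bibitem{BZ} Yu.~D. Burago and V.~A. Zalgaller, \emph{Geometric Inequalities}. Springer, 1988.

\bibitem{CC} E.~Calabi and J.~Cao, Simple closed geodesics on convex surfaces. \emph{J. Differential Geom.} 36 (1992), 517--549.

\bibitem{CCELW} E.~W. Chambers, \'E.~Colin de Verdi\`ere, J.~Erickson, F.~Lazarus and K.~Whittlesey, Splitting (complicated) surfaces is hard. \emph{Comput. Geom.} 41 (2008), 94--110.

\bibitem{CdM} J.~Chartier and A.~de Mesmay, Finding weakly simple closed quasigeodesics on polyhedral spheres. arXiv:2203.05853.

\bibitem{Ch} Jinxuan Chen, Bounding shortest closed geodesics with diameter on compact 2-dimensional orbifolds homeomorphic to $S^2$. arXiv:2406.02781.

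\bibitem{CH} Jindong Chen and Y.~Han, Shortest paths on a polyhedron. In \emph{Proc. 6th Symposium on Computational Geometry}, 1990, 360--369.

\bibitem{Cr} C.~B. Croke, Poincar\'e's problem and the length of the shortest closed geodesic on a convex hypersurface. \emph{J. Differential Geom.} 17 (1982), 595--634.

\bibitem{DHK} E.~D. Demaine, A.~C. Hesterberg and J.~S. Ku, Finding closed quasigeodesics on convex polyhedra. In \emph{Proc. 36th Symposium on Computational Geometry}, 2020; full version arXiv:2008.00589.

\bibitem{DO} E.~D. Demaine and J.~O'Rourke, \emph{Geometric Folding Algorithms: Linkages, Origami, Polyhedra}. Cambridge University Press, 2007.

\bibitem{Ek} I.~Ekeland, On the variational principle. \emph{J. Math. Anal. Appl.} 47 (1974), 324--353.

\bibitem{NR} A.~Nabutovsky and R.~Rotman, The length of the shortest closed geodesic on a 2-dimensional sphere. \emph{Int. Math. Res. Not.} (2002), 1211--1222.

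\bibitem{OV} J.~O'Rourke and C.~V\^ilcu, Simple closed quasigeodesics on tetrahedra. \emph{Information} 13 (2022), 238; arXiv:2203.04745.

\bibitem{PP} J.~K. Park and C.~A. Phillips, Finding minimum-quotient cuts in planar graphs. In \emph{Proc. 25th ACM Symposium on Theory of Computing}, 1993, 766--775.

\bibitem{Pog} A.~V. Pogorelov, Quasi-geodesic lines on a convex surface. \emph{Mat. Sbornik} 25 (1949), 275--306.

\bibitem{Po} H.~Poincar\'e, Sur les lignes g\'eod\'esiques des surfaces convexes. \emph{Trans. Amer. Math. Soc.} 6 (1905), 237--274.

\end{thebibliography}

\end{document}
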